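\documentclass[reqno, 11pt, a4paper, oneside]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{que}{Question}
\def\K{\mathbb{K}}
\def\R{\mathbb{R}}
\def\Dc{\mathcal{D}}
\def\Ec{\mathcal{E}}
\def\Ic{\mathcal{I}}
\def\Qc{\mathcal{Q}}
\def\Wc{\mathcal{W}}

\title{Sharp concentration estimates for incidences of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the degree of incidence between two families of varieties of arbitrary dimensions and degrees, over any field, in terms of how one of them concentrates on other varieties. This extends a theorem of Walsh from codimension one to every codimension and removes the logarithmic losses from an estimate of Tidor, Yu and Zakharov. Already in codimension one the new bound can be smaller than Walsh's by a power, and in that case we show it has the right order of magnitude for all values of the concentration parameters. As an application, the Guth--Katz exponent for intersection points of curves in $n$-space follows from non-concentration in only two dimensions.
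\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Guth and Katz \cite{GK} proved that $L$ lines in $\R^3$ meet in $O(L^{3/2})$ points unless many of them lie in a plane or a quadric. Walsh \cite{W2} found a form of this principle that holds in every dimension, over every field and for varieties of any degree. To recall it, let $\K$ be an algebraically closed field (other fields are covered by passing to the algebraic closure). Throughout, $S$ and $T$ are finite sets of irreducible varieties in $\K^n$ and
$$ \dim(S)=s<\dim(T)=l<n, \qquad k=l-s, \qquad c=n-l.$$
The degree of a set of varieties is the sum of the degrees of its members. Let $T_W$ consist of the members of $T$ contained in $W$, and put
$$ \Ic(S,T)=\sum_{p \in S} \deg(p) \, |\{ t \in T : p \subseteq t \}|, \qquad \Dc_m(T)=\max_{\dim(W)=m} \frac{\deg(T_W)}{\deg(W)}.$$
The main result of \cite{W2} says that if $k=1$, then
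\begin{equation}
\label{walsh}
\Ic(S,T) \lesssim_n \sum_{1 \le m \le n-s} \deg(S)^{1/m} \deg(T)^{1-1/m} \Dc_{m+s}(T)^{1/m}.
\end{equation}
The case $k \ge 2$ was left open there. It also turns out that for some values of the $\Dc_m(T)$ no configuration comes close to (\ref{walsh}). We therefore study the following problem.

\begin{que}
\label{Q}
Given the dimensions and degrees of $S$ and $T$, and the concentration of $T$, how large can $\Ic(S,T)$ be?
\end{que}

For $k \ge 2$ one has to account for varieties that meet members of $T$ in large dimension without containing them \cite{DS,TYZ,W2}. Write $\deg_j(X)$ for the total degree of the $j$-dimensional irreducible components of $X$. For $0 \le e \le c$, let
$$ \Ec_e=\Ec_e(T)=\sup \left\{ \frac{\sum_{t \in T} \deg_j(t \cap W)}{\deg(W)} : j>s, \ W \text{ irreducible}, \ \dim(W)=j+e \right\}.$$
Cutting $W$ by general hyperplanes shows that $j=s+1$ suffices, so these are the parameters $\Dc^{k-1}_{s+1+e}$ of Tidor, Yu and Zakharov \cite{TYZ}. Bezout's theorem gives $\Ec_e \le \Ec_c=\deg(T)$, while $\Ec_0$ is the largest number of members of $T$ sharing a variety of dimension $s+1$. If $k=1$, then $\Ec_e=\Dc_{l+e}(T)$. Our first result is thus an extension of (\ref{walsh}) to the whole range of dimensions.

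\begin{teo}
\label{A}
For every $k \ge 1$,
$$ \Ic(S,T) \le \Ec_0 \deg(S) + O_n \Big( \sum_{1 \le e \le c} \deg(S)^{\frac{k}{k+e}} \deg(T)^{\frac{e}{k+e}} \Ec_e^{\frac{k}{k+e}} \Big).$$
\end{teo}

Define the \emph{depth} of an irreducible variety $p$ of dimension $s$ as the minimum, over all irreducible $W \supsetneq p$, of the number of $t \in T$ that contain $p$ but not $W$. For an integer $r \ge 1$, let $\Qc_r(T)$ be the set of those $p$ of depth at least $r$. Thus $p \in \Qc_1(T)$ exactly when $p$ is a component of an intersection of members of $T$, and in particular $\Qc_r(T)$ is finite. If no two members of $T$ meet in dimension greater than $s$, as is automatic for $k=1$, then $\Qc_r(T)$ consists of those $p$ lying in at least $r+1$ members.

\begin{teo}
\label{B}
For every $k \ge 1$ and $r \ge 1$,
$$ \deg(\Qc_r(T)) \lesssim_n \frac{\deg(T)}{r} \sum_{1 \le e \le c} \left( \frac{\Ec_e}{r} \right)^{k/e}.$$
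\end{teo}

The closest earlier result is \cite[Theorem 2.1]{TYZ}, whose proof is deferred there to a companion paper. It is the case $r=1$ of this bound, for flats meeting pairwise in dimension at most $s$, with an additional factor $(\log |T|)^k$. Its authors note that their method also gives incidence bounds and extends to other varieties, with polylogarithmic losses. Theorem \ref{B} has no such loss and needs no transversality. For $k=1$ it removes the term depending on the freeness of $S$ from \cite[Theorem 1.3]{W2}.

Both theorems follow from a stronger one. For $1 \le e \le c$ and $d \ge 1$, let
$$ u_e(d)=\min \left\{ d, \ \min_{e<f \le c} \left( \frac{\Ec_f}{r d^e} \right)^{\frac{1}{f-e}} \right\},$$
with $u_c(d)=d$, and define
\begin{equation}
\label{psi}
\Psi(r)=\sum_{1 \le e \le c} \ \sum_{\substack{d \in \{1,2,4,\ldots\} \\ r d^e \le \Ec_e}} d^{k+e} u_e(d)^{c-e}.
\end{equation}
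Each term describes a configuration made of $u_e(d)^{c-e}$ flats of dimension $l+e$, where each flat carries members of $T$ of total degree about $rd^e$ and about $d^{k+e}$ members of $\Qc_r(T)$. The following is our main result.

\begin{teo}
\label{C}
For every $k \ge 1$ and $r \ge 1$ we have $\deg(\Qc_r(T)) \lesssim_n \Psi(r)$. Moreover,
\begin{equation}
\label{main}
\Ic(S,T) \le \Ec_0 \deg(S) + O_n \Big( \max_{r \ge 1} \, r \min \{ \deg(S), \Psi(r) \} \Big).
\end{equation}
\end{teo}

\subsection{Optimality}

Write $\Psi^{\ast}(r)$ for the largest term in (\ref{psi}).

\begin{teo}
\label{D}
Let $1 \le E_1 \le \cdots \le E_c$, with $E_e^{1/e}$ non-increasing in $e$, and let $1 \le r \le E_c$ be an integer. Define $\Psi$ and $\Psi^{\ast}$ with $E_e$ in place of $\Ec_e$. Then there is a set $T$ with $\Ec_0(T) \lesssim_n 1$ and $\Ec_e(T) \lesssim_n E_e$ for $1 \le e \le c$, such that the number of flats in $\Qc_r(T)$ is $\gtrsim_n \Psi^{\ast}(r)$. If $k=1$, this number can be taken to be $\gtrsim_n \Psi(r)$.
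\end{teo}

When $k=1$, the parameters of every non-empty family satisfy these hypotheses up to constants (Lemma \ref{adm}). Choosing $S$ among the flats in Theorem \ref{D} attains the second term of (\ref{main}), and choosing it inside a single $l$-flat attains the first. So \emph{in the setting of (\ref{walsh}), the bound (\ref{main}) answers Question \ref{Q} up to constants for all values of the parameters}.

For $k \ge 2$, we check in \S \ref{last} that $\Psi(r) \sim_n \Psi^{\ast}(r)$ unless $k+e$ divides $e(k+c)$ for some $1 \le e<c$. In those exceptional dimensions our upper and lower bounds may differ by a factor $O_n(\log(2E_c))$, and we do not know whether that factor is needed. The gap never occurs when $1,E_1,\ldots,E_c$ is log-concave. For such sequences Theorem \ref{B} is itself sharp, for every $k$.

To illustrate the gain over (\ref{walsh}), consider curves of total degree $L$. The results of \cite{W2} give the expected exponent $n/(n-1)$ for their intersection points when $\Dc_m(T) \lesssim_n L^{(m-1)/(n-1)}$ for all $2 \le m \le n-1$. Two of these conditions are enough.

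\begin{coro}
\label{E}
Let $n \ge 3$ and $L \ge 2$. Let $T$ be a set of irreducible curves in $\K^n$ with $\deg(T) \lesssim_n L$, and let $N$ be the number of points lying on at least two of them.
\begin{enumerate}
\item If $\Dc_m(T) \lesssim_n L^{\frac{m-1}{n-1}}$ for $m=\lceil n/2 \rceil$ and for $m=n-1$, then $N \lesssim_n L^{\frac{n}{n-1}}$.
\item If $n=4$ and we only assume $\Dc_3(T) \lesssim L^{2/3}$, then $N \lesssim L^{4/3} \log L$. This order of magnitude is attained by lines.
\end{enumerate}
\end{coro}

In the second case $\Dc_2(T)$ can be as large as $L^{2/3}$, and the bound of \cite{W2} is then no better than $L^{5/3}$. Similarly, for $L^{3/2}$ points (\ref{walsh}) then allows $L^{19/12}$ incidences, while (\ref{main}) gives $L^{3/2}+O(L^{4/3}\log L)$.

\subsection{Overview of the method}

Let $X_D(S)$ be the common zero set of the polynomials of degree at most $D$ that vanish on $S$. Bezout's theorem counts the incidences $p \subseteq t$ for which $p$ is a component of $t \cap X_D(S)$. We delete, one at a time, the members of $S$ that have many incidences of this kind. When none is left we double $D$ and continue.

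The main task is to show that the set on which this process stalls has a small Hilbert function at degree $D$. Apart from a portion that is negligible for the Hilbert function, each of its members lies on a single component $W$ of $X_v(S)$ for some $v \sim_n D$. The depth condition then forces $T$ to concentrate on these components. Only $O_n(1)$ degrees $v$ are examined for each $D$, which is why no logarithm is lost.

The improvement over (\ref{walsh}) has a different source. A family of many varieties $W$ lies in a variety of larger dimension and much smaller degree. If $T$ concentrates on each $W$, it concentrates even more on this larger variety. Hence every $\Ec_f$ with $f>e$ limits how often a concentration of size $\Ec_e$ can occur, whereas (\ref{walsh}) reflects only the case $f=c$.

We do not use the partitioning arguments of \cite{W2}, but several ideas come from earlier work. The sets $X_D(S)$ are the finite degree closures of Nie and Wang \cite{NW}. Our estimates on Hilbert functions are in the line of Chardin \cite{Ch} and Chardin and Philippon \cite{CP}, whose work also underlies \cite{W1,W2}. Comparing the Hilbert function of a union with those of its components is how Koll\'ar \cite{K} counts intersections of lines. Pigeonholing for a component common to two members of a chain is familiar from Faltings' product theorem \cite{F}.

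\subsection{Organisation of the paper}

Section \ref{s2} collects the algebraic tools. Section \ref{s3} bounds the intersections of $T$ with a set defined in degree $D$, and Section \ref{s4} studies the sets on which the deletion process stalls. The upper bounds are proved in Section \ref{s5} and the lower bounds in Section \ref{s6}.

\section{Preliminaries}
\label{s2}

We fix notation in \S \ref{not}, put Bezout's inequality in a convenient form in \S \ref{alg}, and estimate Hilbert functions in \S \ref{hil}.

\subsection{Notation}
\label{not}

Implicit constants depend only on $n$ unless we say otherwise. Components are always irreducible components, and a \emph{scale} is one of the numbers $1,2,4,\ldots$. If $Y \subseteq X$ is irreducible, $\dim_Y(X)$ is the largest dimension of a component of $X$ containing $Y$. For $v>0$, the \emph{$v$-weight} of an irreducible variety $W$ is
$$ \|W\|_v=v^{\dim(W)} \deg(W).$$
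The weight of a finite family is the sum of the weights of its members, and the weight of an algebraic set is that of its family of components.

Let $A \subseteq \K^n$ and let $v \ge 0$ be an integer. We write $H_A(v)$ for the dimension of the space of restrictions to $A$ of polynomials of degree at most $v$, and $X_v(A)$ for the common zero set of those polynomials of degree at most $v$ that vanish on $A$. Note that $H_{X_v(A)}(v)=H_A(v)$. A set is \emph{$v$-closed} if it is the zero set of polynomials of degree at most $v$. In these notations a family of varieties stands for its union.

\subsection{Algebraic preliminaries}
\label{alg}

Suppose a polynomial $F$ does not vanish identically on an irreducible variety $V$. Then the components of $V \cap Z(F)$ have dimension $\dim(V)-1$ and total degree at most $\deg(F)\deg(V)$ \cite[I.7]{H}.

Let $v \ge 1$, let $X_1 \supseteq \cdots \supseteq X_N$ be $v$-closed sets and let $W$ be irreducible. We build the \emph{tree of $W$} with respect to this chain as follows. Its root is $W$. Given a node $V \not\subseteq X_N$, take the least $i$ with $V \not\subseteq X_i$ and a polynomial $F$ of degree at most $v$ vanishing on $X_i$ but not on $V$. The children of $V$ are the components of $V \cap Z(F)$. We will mostly use this with $N=1$.

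\begin{lema}
\label{tree}
The nodes of any given dimension have total $v$-weight at most $\|W\|_v$, and every component of every $W \cap X_i$ is a node. In particular, if $X$ is $v$-closed, then $\|W \cap X\|_v \lesssim \|W\|_v$ and $\|X\|_v \lesssim v^n$.
\end{lema}

\begin{proof}
The children of a node weigh no more in total than the node itself, which gives the first claim. Let $Y$ be a component of $W \cap X_i$. If a node contains $Y$ and does not lie in $X_i$, then the polynomial used to cut it vanishes on $X_i$, so one of its children contains $Y$. We eventually reach a node between $Y$ and $W \cap X_i$, and it must be $Y$.
\end{proof}

\subsection{Estimates on Hilbert functions}
\label{hil}

Chardin \cite{Ch} proved that an irreducible variety $W$ of dimension $m$ satisfies
\begin{equation}
\label{chardin}
H_W(v) \le \deg(W) \binom{v+m}{m} \lesssim \|W\|_v \qquad (v \ge 1).
\end{equation}
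We also need three elementary facts.

\begin{lema}
\label{elem}
Let $A,Y_1,\ldots,Y_N \subseteq \K^n$, with repetitions allowed.
\begin{enumerate}
\item If each point of $A$ lies in at least $\rho$ of the $Y_i$, then $\rho H_A(v) \le \sum_i H_{Y_i}(v)$.
\item If $A=\bigcup_i Y_i$ and $\Sigma$ is the set of points in at least two of the $Y_i$, then $H_A(v)+H_{\Sigma}(v) \le \sum_i H_{Y_i}(v)$.
\item $H_A(av) \le a^n H_A(v)$ for every integer $a \ge 1$.
\end{enumerate}
\end{lema}

\begin{proof}
Let $B \subseteq A$ be a maximal set imposing independent conditions in degree $v$. Then $|B|=H_A(v)$ and $|B \cap Y_i| \le H_{Y_i}(v)$, so double counting gives (1). For (2), choose $B$ to extend a maximal independent subset of $\Sigma$. For (3), recall that $H_A(v)$ counts the standard monomials of degree at most $v$ of the ideal of $A$ in a graded monomial order. These are closed under taking divisors, and the map $x^{\alpha} \mapsto x^{\lfloor \alpha/a \rfloor}$ is at most $a^n$-to-one.
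\end{proof}

The next lemma is a version of the lower bound of \cite{CP} in which the components may have different dimensions. Its proof uses the classical duality given by the Bezoutian \cite{SS}.

\begin{lema}
\label{low}
Let $v \ge 1$, let $X$ be $v$-closed and let $\Wc$ be a set of components of $X$. For all integers $w \ge \rho \ge nv$,
$$ H_{\Wc}(w) \ge \sum_{W \in \Wc} \deg(W) \binom{w-\rho+\dim(W)}{\dim(W)}.$$
\end{lema}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $A_0$ be the set of zero-dimensional members of $\Wc$ and $A_1$ the union of the others. We first show that every function on $A_0$ is the restriction of a polynomial of degree at most $nv$ vanishing on $A_1$.

General polynomials $F_1,\ldots,F_n$ of degree at most $v$ vanishing on $X$ have every point of $A_0$ as an isolated common zero. Indeed, no irreducible variety of positive dimension through such a point lies in $X$, so each new polynomial lowers the local dimension. Let $J$ be the ideal they generate and let $B=\prod_{a \in A_0} \K[x]_a/J\K[x]_a$, where $\K[x]_a$ is the local ring at $a$. This is a finite-dimensional quotient of $\K[x]$. Write
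$$ F_i(x)-F_i(y)=\sum_j F_{ij}(x,y)(x_j-y_j), \qquad \Delta=\det(F_{ij}),$$
with $\deg(F_{ij})<v$. By Cramer's rule, $(G(x)-G(y))\Delta$ lies in the ideal generated by the $F_i(x)$ and $F_i(y)$, for every polynomial $G$. For $\lambda$ in the dual module $B^{\ast}$, let $\Phi(\lambda) \in \K[x]$ be obtained by applying $\lambda$ to $\Delta$ in the variable $y$. Then $\deg(\Phi(\lambda)) \le nv$ and
$$ G \, \Phi(\lambda) \equiv \Phi(G\lambda) \pmod J.$$
Taking $G$ to be zero in $B$ but non-zero at a given point of $A_1$, we see that $\Phi(\lambda)$ vanishes on $A_1$.

The congruence also shows that $\Phi$ induces a $B$-linear map $B^{\ast} \to B$. If its kernel were non-zero it would contain a simple submodule, and hence the evaluation at some $a \in A_0$. Then $\Delta(x,a)$ would lie in $J\K[x]_a$. However, $F_i(x)=\sum_j F_{ij}(x,a)(x_j-a_j)$, and Wiebe's lemma \cite{Wi} (see also \cite[Exercise 21.23]{E}) says that if $n$ polynomials with an isolated common zero at $a$ are written in this way, the determinant of the coefficients generates the socle of their local algebra. So it is non-zero there. Our map is therefore injective, hence bijective, and the claim follows. We conclude that $H_{\Wc}(w) \ge |A_0|+H_{A_1}(w)$.

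A general hyperplane $Z(\ell)$ meets each component $W$ of $A_1$ in a set of pure dimension $\dim(W)-1$ and degree $\deg(W)$. The components so obtained are distinct components of $X \cap Z(\ell)$. Multiplication by $\ell$ is injective on the coordinate ring of $A_1$, so
$$ H_{A_1}(w')-H_{A_1}(w'-1) \ge H_{A_1 \cap Z(\ell)}(w').$$
It remains to apply the induction hypothesis inside $Z(\ell)$ and sum over $\rho \le w' \le w$.
\end{proof}

\begin{coro}
\label{hc}
Let $v \ge 1$.
\begin{enumerate}
\item For every $A \subseteq \K^n$ we have $\|X_v(A)\|_v \lesssim H_A(v)$.
\item Let $\Wc$ be a set of components of a $v$-closed set and $\Sigma$ the union of their pairwise intersections. If $D \ge nv$, then $H_{\Sigma}(D) \lesssim (v/D) \|\Wc\|_D$.
\end{enumerate}
\end{coro}

\begin{proof}
For $X=X_v(A)$, Lemma \ref{low} and Lemma \ref{elem}(3) give
$$\|X\|_v \lesssim H_X((n+1)v) \lesssim H_X(v)=H_A(v).$$
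For (2), by Lemma \ref{elem}(2), (\ref{chardin}) and Lemma \ref{low},
$$ H_{\Sigma}(D) \le \sum_{W \in \Wc} \deg(W) \left[ \binom{D+\dim(W)}{\dim(W)}-\binom{D-nv+\dim(W)}{\dim(W)} \right],$$
and the bracket is $O(vD^{\dim(W)-1})$.
\end{proof}

\section{Intersections with closed sets}
\label{s3}

In this section we bound the components of dimension greater than $s$ of the sets $t \cap X$, where $X$ is $D$-closed. We introduce the terminology in \S \ref{s31}, show in \S \ref{s32} how $\Ec_f$ restricts concentration in lower dimensions, and deduce the estimate we need in \S \ref{s33}.

\subsection{Pairs and their excess}
\label{s31}

Let $s<j \le l$. A \emph{$j$-pair} of an algebraic set $X$ is a pair $(t,Y)$, where $t \in T$ and $Y$ is a $j$-dimensional component of $t \cap X$. Its degree and weights are those of $Y$. It is \emph{covered} by a family $\Wc$ if $Y$ lies in a member of $\Wc$. The \emph{excess} of an irreducible variety $W \supseteq Y$ at this pair is
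$$ \dim(W)-\dim_Y(t \cap W).$$
It lies between $0$ and $c$, and equals $\dim(W)-j$ if $W \subseteq X$.

\begin{lema}
\label{exc}
Let $v \ge 1$, let $X$ be $v$-closed and let $W$ be irreducible.
\begin{enumerate}
\item The $j$-pairs of $X$ at which $W$ has excess $f$ have total $v$-weight at most $\Ec_f v^{-f} \|W\|_v$.
\item Let $(t,Y)$ be a $j$-pair of $X$ with $Y \subseteq W$. The tree of $W$ with respect to $X$ has a branch of nodes containing $Y$, starting at $W$ and ending inside $X$, along which the excess falls by $0$ or $1$ at each step.
\end{enumerate}
\end{lema}

\begin{proof}
In (1), $Y$ is a component of $Y' \cap X$ for some component $Y'$ of $t \cap W$ of dimension $\dim(W)-f>s$. These $Y'$, summed over $t$, have total degree at most $\Ec_f \deg(W)$. Now apply Lemma \ref{tree} to each of them.

For (2), suppose a node $V \supseteq Y$ is cut by $F$. Let $Y'$ be a component of $t \cap V$ of largest dimension containing $Y$. As $F$ vanishes on $Y$, some component of $Y' \cap Z(F)$ contains $Y$, and its dimension is at least $\dim(Y')-1$. Pass to a child of $V$ containing this component. Then $\dim(V)$ falls by $1$ and $\dim_Y(t \cap V)$ falls by $0$ or $1$.
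\end{proof}

\subsection{Enlarging a family}
\label{s32}

We want to place a family $\Wc$ inside larger varieties of small degree, on which we can use $\Ec_f$. The difficulty is that $Y$ may then be absorbed by a larger component of the intersection with $t$. We handle this by induction on $j$, at the price of an exceptional family of smaller dimension.

\begin{lema}
\label{enl}
Let $1 \le e<f<c$, $\theta=\frac{c-f}{c-e}$ and $s<j \le l$. Let $D$ be a scale, $X$ a $D$-closed set, and $\Wc$ a finite family of irreducible subvarieties of $X$ of dimension less than $j+f$ with $\|\Wc\|_D \le \eta D^n$. Then there is a finite family $\Wc'$ of irreducible subvarieties of $X$ of dimension less than $j+e$, with $\|\Wc'\|_D \lesssim \eta D^n$, such that the $j$-pairs of $X$ covered by $\Wc$ but not by $\Wc'$ have total $D$-weight
$$ \lesssim \Ec_f D^{n-f} (\eta+\eta^{\theta}).$$
\end{lema}

\begin{proof}
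We use downward induction on $j$. Members of dimension less than $j+e$ can be put in $\Wc'$, and the other dimensions can be treated one at a time. So assume $\Wc$ is non-empty and all its members have dimension $m$, where $j+e \le m<j+f$. Write $P=\deg(\Wc) \le \eta D^{n-m}$. Put $X_w=X_w(\Wc)$ for every scale $w$, and $X_{1/2}=\K^n$. By Corollary \ref{hc}(1), (\ref{chardin}) and Lemma \ref{tree},
\begin{equation}
\label{xw}
\|X_w\|_w \lesssim \min \{ P w^m, w^n \}.
\end{equation}

Given a $j$-pair $(t,Y)$ of $X$ covered by $\Wc$, take the largest $w \in \{1/2,1,2,\ldots\}$ such that either $\dim_Y(X_w) \ge j+f$ or $Y$ is not a component of $t \cap X_w$. This exists because the first condition holds for $w=1/2$, while $X_w=\bigcup \Wc \subseteq X$ for large $w$. By maximality, $(t,Y)$ is a $j$-pair of $X_{2w}$ and $\dim_Y(X_{2w})<j+f$.

\emph{Case 1: some component of $X_w$ containing $Y$ has excess at least $f$.} Apply Lemma \ref{exc}(2) to this component and $X_{2w}$. The last node has excess less than $f$, so some node has excess exactly $f$. The nodes of the trees of all the components of $X_w$ have total $2w$-weight $\lesssim \|X_w\|_w$. By Lemma \ref{exc}(1) and (\ref{xw}), the pairs in this case have total degree
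$$ \lesssim \Ec_f \sum_w w^{-j-f} \min \{ P w^m, w^n \} \lesssim \Ec_f P^{\frac{n-j-f}{n-m}} \le \Ec_f D^{n-j-f} \eta^{\frac{n-j-f}{n-m}},$$
where we used $m<j+f<n$ to sum the two geometric series. The last exponent is at most $1$ and at least $\frac{l-j+c-f}{l-j+c-e} \ge \theta$, so this contribution is acceptable.

\emph{Case 2: every component of $X_w$ containing $Y$ has excess less than $f$.} Then $Y$ is not a component of $t \cap X_w$, for otherwise the choice of $w$ would give $\dim_Y(X_w) \ge j+f$ and we would be in Case 1. Hence $j<l$, which settles the base of the induction. Also $w<D$, since $X_D \subseteq X$, and $w \ge 1$, since $\K^n$ has excess $c$.

Let $Y^+ \supsetneq Y$ be a component of $t \cap X_w$ of the largest possible dimension $j^+$. A component of $X_w$ containing $Y^+$ has dimension less than $j^++f$. For each $w$ and $j^+$, apply the induction hypothesis at scale $w$ to $X_w$ and its components of dimension less than $j^++f$, with $\|X_w\|_w/w^n \lesssim 1$ in place of $\eta$. This gives an exceptional family $\Wc'_{w,j^+}$ of $w$-weight $\lesssim Pw^m$.

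Suppose first that $(t,Y^+)$ is not covered by $\Wc'_{w,j^+}$. Since $Y$ is a component of $Y^+ \cap X_{2w}$, Lemma \ref{tree} and (\ref{xw}) show that for each $w$ these pairs $(t,Y)$ have total degree
$$ \lesssim \Ec_f w^{n-j-f} (P w^{m-n})^{\theta}.$$
As $n-m \le l-j+c-e$, the exponent of $w$ is at least $(l-j)(1-\theta)>0$. The sum over $w<D$ is therefore $\lesssim \Ec_f D^{n-j-f} \eta^{\theta}$, as required.

Suppose finally that $Y^+$ lies in some $V \in \Wc'_{w,j^+}$. Then $V$ has excess less than $e$ at $(t,Y)$. By Lemma \ref{exc}(2), the tree of $V$ with respect to $X_{2w}$ has a node of dimension less than $j+e \le m$ that contains $Y$. For each $w$, all nodes of such dimensions in these trees have total $w$-weight $\lesssim Pw^m$, and so total $D$-weight
$$ \lesssim P w^m (D/w)^{m-1} \le (w/D) \eta D^n.$$
This is summable over $w<D$. We let $\Wc'$ consist of the components of the intersections of these nodes with $X$, and bound its weight by Lemma \ref{tree}.
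\end{proof}

\subsection{The total weight of the pairs}
\label{s33}

Fix an integer $r \ge 1$. For a scale $D$, put
$$ \Gamma(D)=\sum_{1 \le e \le c} \ \sum_{\substack{d \ge D \\ rd^e \le \Ec_e}} d^e u_e(d)^{c-e},$$
where $d$ runs over scales. This function is non-increasing, and summing over all scales gives
\begin{equation}
\label{gam}
\sum_D D^k \Gamma(D) \le 2 \Psi(r).
\end{equation}
A set of pairs is \emph{truncated} if no $Y$ occurs in more than $r$ of them. To \emph{truncate} a set of pairs is to keep exactly $r$ pairs for each $Y$ that occurs more than $r$ times, and all pairs for the other $Y$.

\begin{prop}
\label{pairs}
Let $D$ be a scale, $X$ a $D$-closed set, and $\Wc$ a finite family of irreducible subvarieties of $X$ with $\|\Wc\|_D \le AD^n$. If $\Pi$ is a truncated set of $j$-pairs of $X$ covered by $\Wc$, then
$$ \|\Pi\|_D \lesssim_{n,A} r \|\Wc\|_D + r D^l \Gamma(D).$$
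\end{prop}

\begin{proof}
In this proof constants may depend on $A$. A member of $\Wc$ covering a pair has dimension at most $j+c$. It is therefore enough to prove the result, by induction on $0 \le e \le c$, for families whose members have dimension at most $j+e$. If $e=0$, each $Y$ belongs to $\Wc$ and $\|\Pi\|_D \le r\|\Wc\|_D$.

Let $e \ge 1$. Pairs covered by members of dimension less than $j+e$ are handled by induction. Assign every other pair to one member $W$ that covers it, and write $M_W \deg(W)$ for the total degree of the pairs assigned to $W$. Then $M_W \le \Ec_e$. The members with $M_W<rD^e$ contribute at most $r\|\Wc\|_D$.

For a scale $d \ge D$, let $\Wc_d$ be the set of members of dimension $j+e$ with $rd^e \le M_W<r(2d)^e$, and let $\Pi_d$ be the set of pairs assigned to them. Only scales with $rd^e \le \Ec_e$ occur. Writing $\|\Wc_d\|_D=x_d D^{l+e}$, we have
\begin{equation}
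\label{pid}
\|\Pi_d\|_D \sim r D^l d^e x_d.
\end{equation}
Hence the scales for which $x_d \lesssim u_e(d)^{c-e}$ contribute $\lesssim rD^l\Gamma(D)$.

The hypothesis on $\Wc$ gives $x_d \lesssim d^{c-e}$. Lemma \ref{tree} gives $\|\Pi_d\|_D \le D^l \deg(T)$, so $x_d \lesssim \Ec_c/(rd^e)$. It only remains to consider the scales with $u_e(d)^{f-e}=\Ec_f/(rd^e)$ for some $e<f<c$. For each of them, apply Lemma \ref{enl} to $\Wc_d$ with $\eta=x_dD^{e-c} \lesssim 1$, obtaining a family $\Wc'_d$. If $\Wc'_d$ covers less than half of the weight of $\Pi_d$, then by (\ref{pid})
$$ r D^l d^e x_d \lesssim \Ec_f D^{n-f} (x_d D^{e-c})^{\theta}=\Ec_f D^l x_d^{\theta}.$$
Since $1-\theta=\frac{f-e}{c-e}$, this again says $x_d \lesssim u_e(d)^{c-e}$.

The remaining scales contribute at most twice the weight of the pairs of $\Pi$ covered by $\bigcup_d \Wc'_d$. This family has $D$-weight $\lesssim \sum_d \|\Wc_d\|_D \le \|\Wc\|_D$, and its members have dimension less than $j+e$. The induction hypothesis completes the proof.
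\end{proof}

\section{Stable sets}
\label{s4}

This section bounds the Hilbert function of a set on which the deletion process stalls. Let $S' \subseteq \Qc_r(T)$. We call $p \in S'$ \emph{$D$-removable} from $S'$ if it is a component of $t \cap X_D(S')$ for at least $r/2$ members $t$ of $T$. We say $S'$ is \emph{$D$-stable} if it has no $D$-removable member. Taking $W=\K^n$ in the definition of depth, we see that every $p \in S'$ lies in at least $r$ members of $T$. So if $p$ is a component of $X_D(S')$, it is $D$-removable.

\begin{prop}
\label{stable}
There is a scale $D_0$, depending only on $n$, such that for every scale $D \ge D_0$ and every $D$-stable set $S' \subseteq \Qc_r(T)$,
$$ H_{S'}(D) \lesssim D^l \Gamma(D/D_0).$$
\end{prop}

\begin{proof}
Let $\epsilon \le 1/n$ be a small power of $2$. No implicit constant below depends on it. Put $q=(n+2)^2$ and define $v_0<\cdots<v_q=D$ by
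$$ v_i/D=\epsilon \, (v_{i+1}/D)^n.$$
Let $D_0=D/v_0$. This depends only on $n$ and $\epsilon$, and all the $v_i$ are scales when $D \ge D_0$. Write $X^{(i)}=X_{v_i}(S')$. For $i<q$, let $\Wc_i$ be the set of common components of $X^{(i)}$ and $X^{(i+1)}$, and let $\Sigma_i$ be the union of their pairwise intersections. By Corollary \ref{hc},
\begin{equation}
\label{small}
H_{\Sigma_i}(D) \lesssim \frac{v_i}{D} \|\Wc_i\|_D \le \epsilon \|X^{(i+1)}\|_{v_{i+1}} \lesssim \epsilon H_{S'}(D).
\end{equation}
Let $S_i$ be the set of $p \in S'$ such that exactly one component of $X^{(i)}$ contains $p$, and this component belongs to $\Wc_i$.

We claim that every $p \in S'$ is contained in some $\Sigma_i$ or belongs to some $S_i$. List the dimensions of the components of $X^{(i)}$ containing $p$ in non-increasing order. Let $a_i$ and $b_i$ be the first two entries, with $b_i=-1$ if there is only one. Clearly $a_{i+1} \le a_i$. If equality holds, the first component $W$ of $X^{(i+1)}$ belongs to $\Wc_i$. The second one, if it exists, then lies in a component of $X^{(i)}$ other than $W$. So $b_{i+1} \le b_i$, and in case of equality the second component also belongs to $\Wc_i$. The sequence $(a_i,b_i)$ is thus lexicographically non-increasing. It takes fewer than $q$ values, so two consecutive terms agree, and the claim follows.

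Now let $p \in S_i$ and let $W$ be the component of $X^{(i)}$ containing it. Since $p$ is not removable, $W \ne p$. At least $r$ members $t \supseteq p$ fail to contain $W$. By stability, for more than $r/2$ of them $p$ is not a component of $t \cap X_D(S')$. For these $t$, there is a component $Y \supsetneq p$ of $t \cap X^{(i)}$. The uniqueness of $W$ gives $Y \subseteq W$, and $Y \ne W$ because $W \not\subseteq t$.

For $s<j \le l$, let $\Wc_{i,j}$ consist of the members of $\Wc_i$ of dimension greater than $j$. Let $\Pi_j$ be obtained by truncating the set of $j$-pairs of $X^{(i)}$ covered by $\Wc_{i,j}$. We have just shown that every $p \in S_i$ lies in $Y$ for at least $r/2$ of the pairs $(t,Y)$ before truncation, and truncation preserves this property. By Lemma \ref{elem}(1), (\ref{chardin}) and Proposition \ref{pairs} at scale $v_i$,
\begin{align*}
H_{S_i}(D) &\lesssim \frac1r \sum_j (D/v_i)^j \|\Pi_j\|_{v_i} \lesssim \sum_j (D/v_i)^j \left( \|\Wc_{i,j}\|_{v_i} + v_i^l \Gamma(v_i) \right) \\
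&\lesssim \frac{v_i}{D} \|\Wc_i\|_D + D^l \Gamma(v_0).
\end{align*}
Together with the claim and (\ref{small}), this gives
$$ H_{S'}(D) \le \sum_{i<q} \left( H_{\Sigma_i}(D)+H_{S_i}(D) \right) \lesssim \epsilon H_{S'}(D)+D^l\Gamma(D/D_0).$$
The result follows on choosing $\epsilon$ small in terms of $n$.
\end{proof}

\section{Proof of Theorem \ref{C}}
\label{s5}

We first bound $\Qc_r(T)$ and then deduce the other upper bounds of the introduction.

\subsection{The deletion process}

Assume $\Qc_r(T)$ is non-empty, so that $r \le \deg(T)$. Start with $S'=\Qc_r(T)$ and run through the stages $D=D_0,2D_0,4D_0,\ldots$. During stage $D$, delete $D$-removable members from the current set $S'$, one at a time, until a $D$-stable set $S_D$ remains. For large $D$ every subfamily of $\Qc_r(T)$ has a $D$-closed union, so everything is eventually deleted.

Put $Z_D=X_D(S_D)$ and $Z_{D_0/2}=\K^n$. The sets $X_D(S')$ seen during stage $D$ form a decreasing chain of $D$-closed subsets of $Z_{D/2}$, ending with $Z_D$. Let $\Pi_D$ be obtained by truncating the set of all $j$-pairs of $Z_D$, $s<j \le l$.

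For each $p \in \Qc_r(T)$ there are at least $r/2$ members $t$ such that $p$ is a component of $t \cap X$ for some set $X$ in one of the chains. Given such a $t$, consider the first stage $D$ at which this happens. Then $p$ lies in $t \cap Z_{D/2}$ and is not a component of it. So it lies in a component $Y$ of dimension greater than $s$, and it is a component of $Y \cap X$. We say $p$ is \emph{charged} to $(D,Y)$.

Let $\mu(D,Y)$ be the number of $t$ for which $Y$ is a component of $t \cap Z_{D/2}$. The sum of $\mu(D,Y)$ over the $(D,Y)$ to which $p$ is charged is at least $r/2$, and therefore so is the sum of $\min\{r,\mu(D,Y)\}$. On the other hand, Lemma \ref{tree} applied to $Y$ and the chain of stage $D$ shows that the $p$ charged to $(D,Y)$ have total degree at most $D^{-s}\|Y\|_D$. Hence
\begin{equation}
\label{charge}
\frac r2 \deg(\Qc_r(T)) \le \sum_{D \ge D_0} D^{-s} \|\Pi_{D/2}\|_D \lesssim \deg(T)+\sum_{D \ge D_0} D^{-s} \|\Pi_D\|_D.
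\end{equation}
By Proposition \ref{pairs}, Corollary \ref{hc}(1) and Proposition \ref{stable},
$$ \|\Pi_D\|_D \lesssim r \|Z_D\|_D+rD^l\Gamma(D) \lesssim rD^l \Gamma(D/D_0).$$
Inserting this in (\ref{charge}) and using (\ref{gam}), we obtain $\deg(\Qc_r(T)) \lesssim \deg(T)/r+\Psi(r)$. The largest term of (\ref{psi}) with $e=c$ is $\gtrsim \deg(T)/r$, so the first assertion of Theorem \ref{C} is proved.

\subsection{Incidences}

The number of members of $T$ containing $p$ exceeds the depth of $p$ by at most $\Ec_0$. Therefore
$$ \Ic(S,T)-\Ec_0\deg(S) \le \sum_{r \ge 1} \deg(S \cap \Qc_r(T)) \lesssim \sum_{r \ge 1} \min \{ \deg(S),\Psi(r) \}.$$
Let $\Psi_e(r)$ be the inner sum in (\ref{psi}). It is non-increasing in $r$, and the substitution $d \mapsto 2d$ shows that $\Psi_e(2^er) \le 2^{-k-e}\Psi_e(r)$. It follows that $\sum_{r \ge r_0} \Psi(r) \lesssim r_0\Psi(r_0)$ for all $r_0 \ge 1$. Taking $r_0$ to be the least positive integer with $\Psi(r_0) \le \deg(S)$, the sum above is $\lesssim (r_0-1)\deg(S)+r_0\Psi(r_0)$. This gives (\ref{main}) and finishes the proof of Theorem \ref{C}.

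\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Every term of (\ref{psi}) satisfies $d^eu_e(d)^{c-e} \le \Ec_c/r$. Summing the resulting geometric series in $d$ gives Theorem \ref{B}. The same estimate gives
$$ r \min \{ \deg(S),\Psi(r) \} \lesssim \sum_{1 \le e \le c} \min \left\{ r\deg(S), \ \deg(T) (\Ec_e/r)^{k/e} \right\}.$$
We obtain Theorem \ref{A} by bounding each minimum by the geometric mean with exponents $\frac{k}{k+e}$ and $\frac{e}{k+e}$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Corollary \ref{E}]
Here $k=r=1$ and $c=n-1$. For (1), choose $R \sim L^{1/(n-1)}$ with $\Ec_f \le R^f$ for all $f \in J=\{ \lceil n/2 \rceil-1, n-2, n-1 \}$. Since $u_e(d) \le d$, the terms of $\Psi(1)$ with $d \le R$ add up to $O(R^n)$. A term with $d>R$ has $e \notin J$. If $f$ is the least element of $J$ greater than $e$, this term is at most
$$ d^{1+e} (R^f/d^e)^{\frac{c-e}{f-e}}=R^n (d/R)^{\frac{f(e+1)-en}{f-e}}.$$
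Either $f<n/2$, or $f=n-2$ and $e \ge n/2$. In both cases the exponent is negative, so the sum is $O(R^n)$. For (2) we take $J=\{2,3\}$. The terms with $d>R$ then have $e=1$, $f=2$ and exponent zero, and there are $O(\log L)$ of them.
\end{proof}

\section{Extremal configurations}
\label{s6}

We now prove Theorem \ref{D}. As in the constructions referred to in \cite{W2}, we use varieties of high degree. We first build a configuration inside one flat and then arrange copies of different sizes in general position.

\subsection{A single flat}

\begin{lema}
\label{block}
Let $1 \le e \le c$ and let $r,d \ge 1$ be integers. There is a set $T_0$ of irreducible $l$-dimensional varieties in $\K^{l+e}$ such that $\Qc_r(T_0)$ contains at least $d^{k+e}$ flats and $\Ec_g(T_0) \lesssim (rd^e)^{g/e}$ for $0 \le g \le e$.
\end{lema}

\begin{proof}
Put $h=k+e$ and $q=n+\lceil r^{1/e} \rceil$. For $1 \le i \le h$, let $d_i$ be the least power of the $i$-th prime that is at least $d$, and let $P_i$ be a polynomial in one variable of degree $d_i$ with distinct roots. Define $\pi : \K^s \times \K^h \to \K^h$ by $\pi(x,y)=(P_1(y_1),\ldots,P_h(y_h))$. Choose disjoint sets $\mathcal{H}_1,\ldots,\mathcal{H}_e$, each consisting of $q$ hyperplanes through the origin of $\K^h$. We choose them so that any $h$ among these hyperplanes and the coordinate hyperplanes meet only at the origin. Let
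$$ T_0=\{ \pi^{-1}(H_1 \cap \cdots \cap H_e) : H_i \in \mathcal{H}_i \}.$$

These $q^e$ sets are distinct. To see that they are irreducible of dimension $l$, note that no coordinate $z_i$ vanishes identically on $\Lambda=H_1 \cap \cdots \cap H_e$. So $P_i(y_i)-z_i$ is irreducible over $\K(\Lambda)$, by Gauss's lemma. The corresponding field extensions have pairwise coprime degrees, so their tensor product is a field. The ring $\K[\Lambda][y]/(P_i(y_i)-z_i : 1 \le i \le h)$ is finite and free over $\K[\Lambda]$, and is therefore a domain of dimension $k$.

Every member of $T_0$ contains $\pi^{-1}(0)$, which is a union of at least $d^h$ flats of dimension $s$. A variety of dimension greater than $s$ lies in fewer than $h \le n$ of the hypersurfaces $\pi^{-1}(H)$. Hence these flats have depth at least $q^e-n^e \ge r$.

Finally, let $W$ be irreducible of dimension $j+g$ with $j>s$. Intersect it in turn with the hypersurfaces coming from $\mathcal{H}_1,\ldots,\mathcal{H}_e$, in all possible ways, splitting into components after each round. In each round, a piece $V$ of dimension greater than $s$ is left unchanged by at most $n$ choices. The other choices give pieces of one dimension less and total degree $O(qd\deg(V))$. So the final pieces of dimension $j$ have total degree $O((qd)^g\deg(W))$, and they include all $j$-dimensional components of all the $t \cap W$.
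\end{proof}

\subsection{Proof of Theorem \ref{D}}

Fix $e$ and write $b=c-e$. For each scale $d$ with $rd^e \le E_e$, put $M_d=rd^e$, $u_d=u_e(d)$ and $\psi(d)=d^{k+e}u_d^b$. Since the $E_f$ are non-decreasing,
\begin{equation}
\label{cons}
1 \le u_d \le d \le M_d^{1/e}, \qquad M_d u_d^{f-e} \le E_f \quad (e \le f \le c).
\end{equation}

We first select $e$ and a set $\mathcal{R}$ of these scales. For the first assertion, let $\mathcal{R}$ be a single scale with $\psi(d)=\Psi^{\ast}(r)$. For the second, where $k=1$, take $e$ with $\Psi_e(r) \gtrsim \Psi(r)$. Let $\mathcal{R}$ consist of the $d$ such that $\psi(d)d^{-1/2} \ge \psi(d')d'^{-1/2}$ for all larger scales $d'$ with $rd'^e \le E_e$. Each $d$ satisfies $\psi(d) \le (d/d')^{1/2}\psi(d')$ for some $d' \ge d$ in $\mathcal{R}$, so $\sum_{d \in \mathcal{R}} \psi(d) \gtrsim \Psi(r)$. Moreover,
\begin{equation}
\label{lac}
M_{d'}u_{d'}^b \le (d/d')^{1/2} M_d u_d^b \qquad (d<d' \text{ in } \mathcal{R}).
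\end{equation}
Thus $u_d$ decreases geometrically along $\mathcal{R}$, and $\mathcal{R}$ is a single scale if $b=0$. If $b=0$, the theorem follows at once from Lemma \ref{block}, since $M_d^{g/e} \le E_e^{g/e} \le E_g$ for $1 \le g \le e$. So assume $b \ge 1$.

Choose disjoint sets $\Omega_d \subseteq \K^b$ of size $\lceil u_d^b \rceil$ for $d \in \mathcal{R}$, with their union $\Omega$ in general position. Then any $N \ge 1$ points of $\Omega$ impose independent conditions in some degree $v \lesssim N^{1/b}$. They therefore form a $(v+1)$-closed set: if $G_z$ are their Lagrange polynomials, they are cut out by $1-\sum_z G_z$ and the products $(x_i-z_i)G_z$. For $z \in \Omega_d$, place in the flat $F_z=\K^{l+e} \times \{z\}$ the family given by Lemma \ref{block} for $d$. Let $T$ be the union of these families. Then $\Qc_r(T)$ contains at least $\sum_{d \in \mathcal{R}} \psi(d)$ flats.

It remains to bound $\Ec_f(T)$. The $F_z$ are disjoint, so $\Ec_0(T) \lesssim 1$. Let $f \ge 1$, and let $W$ be irreducible of dimension $j+f$ with $j>s$. For $t \subseteq F_z$, a $j$-dimensional component of $t \cap W$ is a component of $t \cap V$ for some component $V$ of $W \cap F_z$. Here $\dim(V)=j+g$ with $0 \le g \le \min\{e,f\}$. By Lemma \ref{tree}, the $V$ of this dimension with $z \in \Omega_d$ have total degree $\lesssim u_d^{f-g}\deg(W)$. By Lemma \ref{block}, their contribution to $\sum_t \deg_j(t \cap W)/\deg(W)$ is
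\begin{equation}
\label{contr}
\lesssim M_d^{g/e} u_d^{f-g}.
\end{equation}
If $f \le e$, this is at most $M_d^{f/e}$, and the sum over $d$ is $\lesssim E_e^{f/e} \le E_f$. If $f>e$, it is at most $E_f(u_d/d)^{e-g}$ by (\ref{cons}). This proves the first assertion of the theorem.

For the second assertion, the last bound can be summed over $\mathcal{R}$ when $g<e$. When $g=e$ and $f=c$, we sum (\ref{contr}) using (\ref{lac}). We are left with $g=e<f<c$. Put $a=f-e$, so that $0<a<b$. Since $k=1$ we have $j=l$, and the varieties $V$ in question are the flats $F_z$ contained in $W$. Suppose there are $N$ of them. Their union is $O(N^{1/b})$-closed, so Lemma \ref{tree} gives $N \lesssim N^{a/b}\deg(W)$. By (\ref{cons}) and the geometric decay of $u_d$, the members of $T$ in these flats have total degree
$$ \lesssim \sum_{d \in \mathcal{R}} M_d \min \{N,u_d^b\} \le E_f \sum_{d \in \mathcal{R}} \min \{ Nu_d^{-a}, u_d^{b-a} \} \lesssim E_f N^{1-a/b} \lesssim E_f \deg(W).$$
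This completes the proof of Theorem \ref{D}.

\begin{proof}[Proof of the lower bound in Corollary \ref{E}]
Run the construction with $n=4$, $l=k=e=r=1$, $E_1=E_2=L^{2/3}$ and $E_3=L$. Then $\psi(d)=L^{4/3}$ for all scales $L^{1/3} \le d \le L^{2/3}$. In place of the family of Lemma \ref{block} we may use the $2d$ lines of a $d \times d$ planar grid, which satisfy the conclusion of that lemma.
\end{proof}

\subsection{The range of the parameters}
\label{last}

We finish by verifying the statements made after Theorem \ref{D}.

\begin{lema}
\label{adm}
If $k=1$ and $T$ is non-empty, there are $E_e$ satisfying the hypotheses of Theorem \ref{D} with $\Ec_e(T) \le E_e \lesssim \Ec_e(T)$ for all $1 \le e \le c$.
\end{lema}

\begin{proof}
Passing from a variety to a cone over it shows that $1 \le \Ec_1 \le \cdots \le \Ec_c$. We may therefore take $E_f=\max_{e \ge f} \Ec_e^{f/e}$, provided $\Ec_e^{1/e} \lesssim \Ec_f^{1/f}$ whenever $1 \le f<e$.

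To prove this, let $W$ be irreducible of dimension $l+e$ with $\deg(T_W)=\Ec_e\deg(W)$, and let $D \sim \Ec_e^{1/e}$ be a scale. Put $X_{D/2}=W$, and $X_w=X_w(T_W)$ for scales $w \ge D$. In all cases $\|X_w\|_w \lesssim w^l\deg(T_W)$. For $t \in T_W$, take the largest $w$ with $\dim_t(X_w) \ge l+f$. The tree of some component of $X_w$ with respect to $X_{2w}$ then has a node of dimension $l+f$ containing $t$. All these nodes together have degree $\lesssim \sum_{w \ge D/2} w^{-f}\deg(T_W)$, and they cover $T_W$. Hence $\Ec_f \gtrsim D^f$.
\end{proof}

Next, for fixed $e$, the function $d^{k+e}u_e(d)^{c-e}$ is a minimum of monomials in $d$. Their exponents are $k+c$ and $\frac{f(k+e)-e(k+c)}{f-e}$ for $e<f \le c$. If none of these vanishes, the sum over scales is comparable to its largest term. So $\Psi(r) \sim \Psi^{\ast}(r)$ unless $k+e$ divides $e(k+c)$ for some $1 \le e<c$. In every case (\ref{psi}) has $O(\log(2E_c))$ terms.

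Finally, suppose $1,E_1,\ldots,E_c$ is log-concave. Choose $e$ to maximise $\delta=(E_e/r)^{1/e}$, and a scale $d$ with $\delta/2<d \le \delta$. For $e<f \le c$ we have
$$ \left( \frac{E_f}{rd^e} \right)^{\frac{1}{f-e}} \ge \left( \frac{E_f}{E_e} \right)^{\frac{1}{f-e}} \ge \left( \frac{E_c}{E_e} \right)^{\frac{1}{c-e}},$$
and $\delta^{c-e} \ge E_c/E_e$ by the choice of $e$. Thus $u_e(d)^{c-e} \gtrsim E_c/E_e$ and $\Psi^{\ast}(r) \gtrsim \delta^k E_c/r$, which matches Theorem \ref{B}.

\end{document}
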